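\documentclass[11pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\B}{\mathcal B}
\newcommand{\pe}{\preccurlyeq}
\newcommand{\npe}{\not\preccurlyeq}
\newcommand{\hL}{\widehat L}

\title{The Tits Alternative for Garside Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We prove that every subgroup of a Garside group either contains a free group of rank two or is finitely generated and virtually abelian. The set of simple elements may be infinite, provided that its chains have bounded length. As a consequence, the same alternative holds in every Euclidean Artin--Tits group.

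We attach to a sequence of elements a `black ideal' and a `grey ideal' (Definition~\ref{D:colors}), named after the black and grey arrows of Birman, Gebhardt and Gonz\'alez-Meneses, and show that sequences whose grey ideal is extremal behave like rigid elements. This leads to an alternative for arbitrary group actions on Garside lattices of finite height (Theorem~\ref{T:main}), with no assumption of properness or local finiteness.
\end{abstract}

\tableofcontents

\section{Introduction}

The class of Garside groups goes back to Dehornoy and Paris \cite{DP,Deh}, who isolated the two ingredients of Garside's work on braids \cite{Gar}: a lattice order invariant under left multiplication, and a distinguished element $\Delta$. A great deal is known about single elements of these groups, and much less about their subgroups. The subject of this paper is the {\it Tits alternative}, the statement that every subgroup either is virtually solvable or contains the free group $F_2$. Tits \cite{Tits} proved it for finitely generated linear groups.

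Garside groups are biautomatic \cite{Deh} and Helly \cite{HO}. Their solvable subgroups are finitely generated and virtually abelian, by work of Bestvina \cite{Best}, Charney, Meier and Whittlesey \cite{CMW} and Lee \cite{Lee}. To our knowledge the Tits alternative has remained open for Garside groups, as it has for the two larger classes. The known cases rely on additional structure. Spherical Artin--Tits groups are linear \cite{CW,Digne}, and the alternative holds for groups acting geometrically on CAT(0) cube complexes \cite{SW} or on $2$-dimensional CAT(0) complexes \cite{OP}. We prove it in general, in its strong form: {\it a subgroup of a Garside group either contains $F_2$, or has a subgroup of finite index isomorphic to $\Z^m$} (Theorem~\ref{T:garside}).

Our construction has a parallel in the study of ultra summit sets by Birman, Gebhardt and Gonz\'alez-Meneses \cite{BGGM}. They showed that each arrow leaving an element $X$ is either {\it black}, a prefix of the initial factor of $X$, or {\it grey}, a prefix of the initial factor of $X^{-1}$. The element is rigid exactly when no arrow has both colors. For rigid $X$ of canonical length greater than $1$, black and grey paths spell the prefixes of $(X^m)^\circ$ and of $(X^{-m})^\circ$, where $Y^\circ=Y\Delta^{-\inf(Y)}$ \cite[\S3]{BGGM}. A subgroup need not contain any rigid element. We work with an arbitrary sequence of elements and pass to a limit. This gives two ideals, named after the two colors, which act as the image and the kernel of a limit of matrices. When the grey ideal is extremal, a coarse form of the rigidity condition holds (Theorem~\ref{T:rigid}), and this is enough to produce free subgroups.

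Several ideas are borrowed. The plan of $\S$\ref{S:irreducible} is that of Tits, with a lattice argument in place of the Zariski topology. Our extremal sequences imitate the limits of minimal rank used in \cite{GM,AMS}. The passage to an ultrapower and to a smaller space at infinity is modelled on the theory of CAT(0) spaces \cite{CL}. In $\S$\ref{S:periodic} we use a variant of Bestvina's circumcenters \cite{Best}, and the subdivision which underlies Bessis's divided categories \cite{Bes1}. The language of Garside lattices is taken from Haettel and Huang \cite{HH1}.

The paper is arranged as follows. In $\S$\ref{SS:basic} we fix definitions and prove the few elementary facts we need. In $\S$\ref{S:infinity} we study ideals, and introduce the black and grey ones. The next three sections treat three kinds of actions: irreducible ones, which yield free subgroups ($\S$\ref{S:irreducible}); periodic ones, which yield a homomorphism to $\Z$ ($\S$\ref{S:periodic}); and reducible ones, which are handled by induction ($\S$\ref{S:reducible}). The applications to Garside groups, Artin--Tits groups and torsion groups are in $\S$\ref{S:applications}. Up to that point the proofs use no outside results.

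\subsection{Definitions and basic facts}
\label{SS:basic}

The {\it length} of a chain is its number of strict steps.

\begin{definition}\label{D:lattice}
A {\it Garside lattice} is a lattice $(L,\pe,\vee,\wedge)$ with an automorphism $x\mapsto x\Delta$ such that:
\begin{enumerate}
\item[(A)] $x\prec x\Delta$ for every $x\in L$.
\item[(B)] For all $x,y\in L$ there is $k\in\Z$ with $y\pe x\Delta^k$.
\item[(C)] The lengths of the chains contained in the intervals $[x,x\Delta]$ are bounded.
\end{enumerate}
The least bound in (C) is the {\it height} of $L$, denoted $H$. An {\it action} of a group on $L$ is a left action by lattice automorphisms which commute with $\Delta$.
\end{definition}

The opposite lattice $L^{op}$, with $\Delta^{-1}$ in place of $\Delta$, is a Garside lattice of the same height.

\begin{definition}\label{D:group}
A {\it Garside group} is a group $G$ with a left-invariant lattice order and an element $\Delta$, such that right multiplication by $\Delta$ makes $G$ a Garside lattice.
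\end{definition}

This includes the usual Garside groups, in which $[1,\Delta]$ is finite. A basic example is $\Z^n$, with the product order and $\Delta=(1,\ldots,1)$.

\begin{definition}
For $x,y\in L$ let $s(x,y)=\min\{k\in\Z : y\pe x\Delta^k\}$ and $\ell(x,y)=s(x,y)+s(y,x)$.
\end{definition}

The minimum exists by (A) and (B). We have $s(x,x)=0$ and $s(x,z)\le s(x,y)+s(y,z)$. Hence $\ell$ is a pseudo-metric, and it does not change if either argument is shifted by $\Delta$. In a Garside group, $s(1,g)$ is the supremum of $g$ and $\ell(1,g)$ is its canonical length.

\begin{lemma}\label{L:basic}
Let $L$ be a Garside lattice of height $H$.
\begin{enumerate}
\item If $z\wedge y\Delta\pe y$, then $z\pe y$.
\item The chains in any given interval have bounded length. A nonempty set which is bounded above has a join, equal to the join of a finite subset. The dual statement holds for meets.
\item Let $e_1,\ldots,e_n\in L$. Suppose that for every $j$ there is $p_j\in L$ with $p_j\npe e_j$ and $p_j\pe e_i$ for all $i\neq j$. Then $n\le H$.
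\end{enumerate}
\end{lemma}

\begin{proof}
1. For $k\ge0$ we have $z\wedge y\Delta^{k+1}\pe(z\wedge y\Delta)\Delta^k\pe y\Delta^k$. So $z\wedge y\Delta^k$ does not depend on $k\ge 0$, and for large $k$ it equals $z$.

2. We show by induction on $k\geq 1$ that a chain in $[x,x\Delta^k]$ has at most $(H+1)^k$ elements. Along the chain, $z\wedge x\Delta$ takes at most $H+1$ values. The elements $z$ giving the value $x'$ lie in $[x',x'\Delta^{k-1}]$, so the bound follows. If $Z$ is bounded above and $z_0\in Z$, the joins of the finite subsets of $Z$ containing $z_0$ lie in one interval. A maximal one is the join of $Z$.

3. We may assume $n\ge2$. Let $b=e_1\wedge\cdots\wedge e_n$, and let $b_j=b\Delta\wedge e_1\wedge\cdots\wedge e_j$ for $0\le j\le n$. This is a decreasing sequence in $[b,b\Delta]$. Let $m_j=\bigwedge_{i\ne j}e_i$, so that $m_j\npe e_j$. If $b_{j-1}=b_j$, then $m_j\wedge b\Delta\pe m_j\wedge e_j=b$. By part 1, $m_j\pe b\pe e_j$, a contradiction. So the sequence is strictly decreasing.
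\end{proof}

By part 2, a group with an orbit which is bounded above fixes a point, namely the join of that orbit. We call a group acting on $L$ {\it locally elliptic} if each of its finitely generated subgroups fixes a point.

\section{The structure of a Garside lattice at infinity}
\label{S:infinity}

In $\S$\ref{SS:ideals} we show that the directions at infinity of $L$ form a lattice whose chains have bounded length. In $\S$\ref{SS:colors} we attach two such directions to a sequence of group elements. The main result of the section is Theorem~\ref{T:rigid}.

\subsection{Ideals and their heights}
\label{SS:ideals}

\begin{definition}
An {\it ideal} of $L$ is a nonempty subset which is closed under finite joins and under passing to smaller elements. It is {\it proper} if it is not $L$, and {\it bounded} if it is bounded above. We write $\xi\sqsubseteq\eta$ if $\xi\subset\eta\Delta^k$ for some $k$. Two ideals are {\it equivalent} if each is $\sqsubseteq$ the other. The equivalence class of $\xi$ is denoted $L_\xi$, and the set of all classes is denoted $\B(L)$.
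\end{definition}

The ideals form a lattice under inclusion, on which $\Delta$ acts with $\xi\subset\xi\Delta$. The lattice operations pass to $\B(L)$. The largest element $\mathbf 1$ of $\B(L)$ is the class $\{L\}$. By Lemma~\ref{L:basic}, each bounded ideal has the form $\{x: x\pe z\}$. So the bounded ideals form one class, isomorphic to $L$, and this is the least element $\mathbf 0$ of $\B(L)$.

For any ideal $\xi$ we have $L=\bigcup_k\xi\Delta^k$. Hence the proof of Lemma~\ref{L:basic}(1) applies to ideals:
\begin{equation}\label{E:convex}
\zeta\cap\xi\Delta\subset\xi\quad\Longrightarrow\quad\zeta\subset\xi .
\end{equation}
It also follows that $\xi\ne\xi\Delta$ if $\xi$ is proper. In that case $L_\xi$ is a lattice satisfying (A) and (B).

\begin{lemma}\label{L:height}
For every proper ideal $\xi$, the class $L_\xi$ is a Garside lattice. If $\xi\sqsubseteq\eta$ are proper and not equivalent, then the height of $L_\eta$ is smaller than that of $L_\xi$. In particular, $L_\eta$ has height smaller than $H$ if $\eta$ is proper and unbounded.
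\end{lemma}

\begin{proof}
Let $\xi\sqsubseteq\eta$ be proper and not equivalent. Let $\zeta_0\subsetneq\cdots\subsetneq\zeta_r\subset\zeta_0\Delta$ be a chain in $L_\eta$. Choose $c$ so that $\xi\Delta^c$ meets each of the sets $\zeta_i\setminus\zeta_{i-1}$, and put $\mu=\zeta_0\cap\xi\Delta^c$. Then
$$
\mu\subsetneq\zeta_1\cap\xi\Delta^c\subsetneq\cdots\subsetneq\zeta_r\cap\xi\Delta^c\subset\zeta_0\Delta\cap\xi\Delta^c\subsetneq\zeta_0\Delta\cap\xi\Delta^{c+1}=\mu\Delta .
$$
The last inclusion is strict, since otherwise (\ref{E:convex}) would give $\zeta_0\Delta\subset\xi\Delta^c$. As $\xi\sqsubseteq\zeta_0$, the ideal $\mu$ belongs to $L_\xi$. So $[\mu,\mu\Delta]$ is an interval of $L_\xi$ containing a chain of length $r+1$. Taking $\xi$ bounded shows that every $L_\eta$ satisfies (C), and the other statements follow.
\end{proof}

\begin{corollary}\label{C:chains}
The chains in $\B(L)$ have length at most $H$.
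\end{corollary}

\subsection{Black and grey ideals}
\label{SS:colors}

Let a group $\Gamma$ act on $L$, and fix a base point $o\in L$. Put $t(g)=s(o,go)$. Then $t(gh)\le t(g)+t(h)$ and $\ell(o,go)=t(g)+t(g^{-1})$.

Fix a nonprincipal ultrafilter on $\N$, and let $L^*$, $\Gamma^*$ and $\Z^*$ be the corresponding ultrapowers. Their elements are sequences, two of which are identified if they agree on a set in the ultrafilter. All operations are performed coordinatewise, including $t:\Gamma^*\to\Z^*$ and $x\Delta^k$ for $k\in\Z^*$. We regard $L$, $\Gamma$ and $\Z$ as the constant sequences, and call an element of $\Z^*$ {\it finite} if it lies in $\Z$. Let
$$
\hL=\{x\in L^* : \ o\Delta^{-k}\pe x\pe o\Delta^k\ \mbox{ for some }k\in\N\}.
$$
This is a Garside lattice of height $H$ which contains $L$, and $\Gamma$ acts on it.

\begin{definition}\label{D:colors}
For $g\in\Gamma^*$ put $\rho(g)=g^{-1}o\,\Delta^{t(g)}\in L^*$. The {\it grey ideal} of $g$ is
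$$
\eta(g)=\{z\in\hL : z\pe\rho(g)\}.
$$
The {\it black ideal} $\xi(g)$ is the ideal of $\hL$ generated by the elements $o\vee go\,\Delta^{k-t(g)}$, $k\in\N$.
\end{definition}

\begin{example}
If $L$ is a Garside group and $o=1$, then $\rho(g)=(g^{-1})^\circ$. If $\ell(1,g)$ is not finite, the generators of $\xi(g)$ are prefixes of $g^\circ$. So for $g=(X^m)_m$, with $X$ rigid, the two ideals are generated by limits of the conjugating elements which are called grey and black in \cite{BGGM}.

Now let $L=\Z^n$ and $o=0$, and let $g$ be the translation by $(g_1,\ldots,g_n)\in(\Z^*)^n$. Then $t(g)=\max g_i$. The black ideal is unbounded in the coordinates for which $t(g)-g_i$ is finite, and the grey ideal is unbounded in the others.
\end{example}

\begin{lemma}\label{L:colors}
For every $g\in\Gamma^*$, the ideal $\xi(g)$ is unbounded, and $\eta(g)$ is a proper ideal containing $o$. Moreover, $\eta(g)$ is bounded if and only if $\ell(o,go)$ is finite.
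\end{lemma}

\begin{proof}
We have $s(o,\,o\vee go\Delta^{k-t(g)})=k$, so $\xi(g)$ is unbounded. The definition of $t(g)$ says that $o\pe\rho(g)$ and $o\Delta\npe\rho(g)$. Finally, $s(o,\rho(g))=\ell(o,go)$. If this is finite, then $\rho(g)\in\hL$ bounds $\eta(g)$. Conversely, if $o\Delta^k$ bounds $\eta(g)$ with $k\in\N$, then $\rho(g)\wedge o\Delta^{k+1}\pe o\Delta^k$. Lemma~\ref{L:basic}(1), applied in each coordinate, gives $\rho(g)\pe o\Delta^k$.
\end{proof}

\begin{definition}
A pair $(g,h)$ of elements of $\Gamma^*$ is {\it additive} if $t(g)+t(h)-t(gh)$ is finite. An element $h\in\Gamma^*$ is {\it extremal} if the height of $\hL_{\eta(h)}$ is the least possible among all elements of $\Gamma^*$.
\end{definition}

Extremal elements exist, since heights are positive integers. Multiplying an element of $\Gamma^*$ on either side by an element of $\Gamma$ changes $t$ by a finite amount. We will use this without further mention.

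\begin{lemma}\label{L:additive}
Let $g,h\in\Gamma^*$ and $\gamma\in\Gamma$. If $\gamma\,\xi(h)\not\sqsubseteq\eta(g)$, then $t(g)+t(h)-t(g\gamma h)$ is finite.
\end{lemma}

\begin{proof}
This difference is at least $-t(\gamma)$. If it is not finite, then $g\gamma ho\pe o\Delta^{t(g)+t(h)-k}$ for every $k\in\N$. That is, $\gamma ho\,\Delta^{k-t(h)}\pe\rho(g)$. Also $\gamma o\pe o\Delta^c\pe\rho(g)\Delta^c$, where $c=\max(t(\gamma),0)$. Hence $\gamma\,\xi(h)\subset\eta(g)\Delta^c$.
\end{proof}

\begin{theorem}\label{T:rigid}
Let $h$ be extremal and let $(g,h)$ be additive. Then $gh$ is extremal, and there is $c\in\N$ such that
\begin{equation}\label{E:rigid}
\rho(g)\wedge ho\,\Delta^{k-t(h)}\pe o\Delta^c\qquad\mbox{for every }k\in\N .
\end{equation}
\end{theorem}

\begin{proof}
Let $d=t(g)+t(h)-t(gh)\in\N$, and let
$$
y=h^{-1}\rho(g)\Delta^{t(h)}=\rho(gh)\Delta^d .
$$
From $o\pe\rho(g)$ we get $\rho(h)\pe y$, so $\eta(h)\subset\eta(gh)\Delta^d$. Since $h$ is extremal, Lemma~\ref{L:height} shows that $\eta(h)$ and $\eta(gh)$ are equivalent. So $gh$ is extremal, and $\eta(gh)\Delta^d\subset\eta(h)\Delta^c$ for some $c\in\N$.

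For $k\in\N$, the element $y\wedge o\Delta^k$ lies between $o$ and $o\Delta^k$, so it belongs to $\eta(gh)\Delta^d$. Therefore $y\wedge o\Delta^k\pe h^{-1}o\,\Delta^{t(h)+c}$. Applying $h$ and shifting by $\Delta^{-t(h)}$ gives (\ref{E:rigid}).
\end{proof}

If $X$ is a rigid element of a Garside group, $o=1$ and $g=h=(X^m)_m$, then (\ref{E:rigid}) holds with $c=0$, because the initial factors of $X$ and $X^{-1}$ have no common prefix. Thus (\ref{E:rigid}) says that the two colors overlap by at most a bounded amount.

\begin{corollary}\label{C:extremal}
If $h$ is extremal and $\gamma\in\Gamma$, then $\gamma h$ and $h\gamma$ are extremal.
\end{corollary}

\begin{proof}
The pair $(\gamma,h)$ is additive, and $\eta(h\gamma)$ is equivalent to $\gamma^{-1}\eta(h)$.
\end{proof}

\section{Irreducible actions}
\label{S:irreducible}

\begin{definition}
The action of $\Gamma$ on $L$ is {\it irreducible} if $\mathbf 0$ and $\mathbf 1$ are the only elements of $\B(\hL)$ with a finite $\Gamma$-orbit. It is {\it periodic} if $\ell(o,\gamma o)$ is bounded as $\gamma$ ranges over $\Gamma$.
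\end{definition}

In a Garside group with $[1,\Delta]$ finite, the group $\langle X\rangle$ acts periodically exactly when some nontrivial power of $X$ is a power of $\Delta$. In this section we find a free subgroup for every irreducible action which is not periodic.

\subsection{Moving ideals into general position}

\begin{lemma}\label{L:generic}
Suppose that the action is irreducible. Let $\xi_1,\ldots,\xi_n$ be unbounded ideals and $\eta_1,\ldots,\eta_n$ proper ideals of $\hL$. Then there is $\gamma\in\Gamma$ such that $\gamma\xi_i\not\sqsubseteq\eta_i$ and $\gamma^{-1}\xi_i\not\sqsubseteq\eta_i$ for all $i$.
\end{lemma}

\begin{proof}
Write $\B=\B(\hL)$, and identify ideals with their classes. Let $P=\B^n\times(\B^{op})^n$, with the product order $\le$ and the diagonal action. By Corollary~\ref{C:chains}, the chains in $P$ have bounded length. Define the {\it rank} of $z\in P$ as the largest length of a chain below $z$. It is strictly increasing and $\Gamma$-invariant.

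Let $x=(\xi_1,\ldots,\xi_n,\eta_1,\ldots,\eta_n)$. No coordinate of $x$ is the least element of its factor. Call a finite set $Z\subset P$ a {\it cover} if it does not contain the largest element of $P$, and every $\gamma x$ is below some element of $Z$.

The relation $\gamma\xi_i\sqsubseteq\eta_i$ says that the $i$-th coordinate of $\gamma x$ is at most $\eta_i$. The relation $\gamma^{-1}\xi_i\sqsubseteq\eta_i$ says that the $(n+i)$-th coordinate is at most $\xi_i$ in $\B^{op}$. So if the lemma fails, a cover exists.

Count the elements of each rank in a cover, starting with the highest rank, and choose a cover $Z$ for which this list is lexicographically least. Let $z\in Z$ have maximal rank, and let $\gamma\in\Gamma$. Since $\gamma Z$ is a cover, so is
$$
(Z\setminus\{z\})\cup\{z\wedge\gamma z' : z'\in Z\}.
$$
By minimality, the new elements cannot all have smaller rank than $z$. Hence $z\le\gamma z'$ for some $z'\in Z$, and comparing ranks gives $z=\gamma z'$. Thus the orbit of $z$ is contained in $Z$, and is finite.

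By minimality again, $z$ is above some $\gamma x$, so none of its coordinates is the least element of its factor. Some coordinate is not the largest element either. That coordinate contradicts irreducibility.
\end{proof}

\subsection{Free subgroups}

The next lemma is a version of the fact that normal forms can be recognized by looking at consecutive factors.

\begin{lemma}\label{L:local}
Let $y_0,\ldots,y_m\in L$, with $m\ge 1$, satisfy $y_{i-1}\wedge y_{i+1}\Delta\pe y_i$ for $0<i<m$. If $y_m\Delta\npe y_{m-1}$, then $y_m\Delta\npe y_0$.
\end{lemma}

\begin{proof}
We show by induction that $y_0\wedge y_{i+1}\Delta\pe y_i$ for $0\le i<m$. This is clear for $i=0$. For $i>0$, the induction hypothesis gives
$$
(y_0\wedge y_{i+1}\Delta)\wedge y_i\Delta\ \pe\ y_{i-1}\wedge y_{i+1}\Delta\ \pe\ y_i ,
$$
and Lemma~\ref{L:basic}(1) applies. The case $i=m-1$ proves the lemma.
\end{proof}

\begin{theorem}\label{T:free}
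If the action of $\Gamma$ on $L$ is irreducible and not periodic, then $\Gamma$ contains $F_2$.
\end{theorem}

\begin{proof}
Let $h\in\Gamma^*$ be extremal. Since the action is not periodic, some element of $\Gamma^*$ has an unbounded grey ideal (Lemma~\ref{L:colors}). By Lemma~\ref{L:height}, $\eta(h)$ is unbounded too, so $t(h)+t(h^{-1})$ is not finite. We now apply Lemmas~\ref{L:generic} and~\ref{L:additive} three times. Their hypotheses hold by Lemma~\ref{L:colors}.

First choose $\gamma\in\Gamma$ such that the pairs $(h^{-1}\gamma^{\pm1},h)$ are additive, and put $g=h^{-1}\gamma h$. By Theorem~\ref{T:rigid}, both $g$ and $g^{-1}$ are extremal. Both $t(g)$ and $t(g^{-1})$ differ from $t(h)+t(h^{-1})$ by a finite amount, so they exceed every integer.

Next choose $\beta\in\Gamma$ such that $(g\beta,g)$ and $(g^{-1}\beta^{-1},g^{-1})$ are additive, and put $a=g\beta$. Then $(a,a)$ and $(a^{-1},a^{-1})$ are additive.

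Finally choose $\delta\in\Gamma$ such that the eight pairs $(a^{\pm1}\delta^{\pm1},a^{\pm1})$ are additive, and put $b=\delta a\delta^{-1}$.

Let $S=\{a,a^{-1},b,b^{-1}\}$, regarded as an alphabet of four letters. Every letter is extremal by Corollary~\ref{C:extremal}, and every pair of letters $(u,v)$ with $v\ne u^{-1}$ is additive. By Theorem~\ref{T:rigid} there is one $c\in\N$ such that, for all these pairs,
\begin{equation}\label{E:pingpong}
t(u)>c\qquad\mbox{and}\qquad u^{-1}o\,\Delta^{t(u)}\wedge vo\,\Delta^{2c+1-t(v)}\pe o\Delta^c .
\end{equation}
These are finitely many conditions, so they all hold in some coordinate of the ultrapower. We may therefore assume that $a,b\in\Gamma$ satisfy (\ref{E:pingpong}).

Let $u_1\cdots u_m$ be a nonempty reduced word in $S$. Put
$$
T_i=\sum_{j\le i}(t(u_j)-c),\qquad y_i=u_1\cdots u_i\,o\,\Delta^{-T_i}\qquad(0\le i\le m).
$$
Take (\ref{E:pingpong}) for $(u,v)=(u_i,u_{i+1})$, apply $u_1\cdots u_i$, and shift by $\Delta^{-T_i-c}$. The result is $y_{i-1}\wedge y_{i+1}\Delta\pe y_i$. Moreover $s(y_{m-1},y_m\Delta)=c+1>0$. By Lemma~\ref{L:local}, $y_m\Delta\npe o$. This means that $t(u_1\cdots u_m)\ge T_m\ge m$, so $u_1\cdots u_m\ne1$. Hence $a$ and $b$ generate a free group of rank two.
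\end{proof}

\section{Periodic actions}
\label{S:periodic}

We now consider actions at the opposite extreme, which stay at bounded distance from one $\Delta$-orbit. If the intervals of $L$ are finite, a subgroup of finite index preserves that orbit. In general some work is needed. Diameters in this section are taken with respect to $\ell$.

\begin{lemma}\label{L:center}
If the action of $\Gamma$ is periodic, there is a nonempty sublattice $M\subset L$, invariant under $\Gamma$ and $\Delta^{\pm1}$, of diameter at most $(H+1)^2$.
\end{lemma}

\begin{proof}
Let $w$ be the least diameter of a nonempty set $Y$ invariant under $\Gamma$ and $\Delta^{\pm1}$. It is finite by hypothesis. The ball $\{z:\ell(x,z)\le w\}$ is the union of the intervals $[x\Delta^k,x\Delta^{k+w}]$, so it is a sublattice. Hence the sublattice $M$ generated by $Y$ lies in every such ball centered in $Y$. So $Y$, and therefore $M$, lies in every such ball centered in $M$. Thus $M$ has diameter $w$.

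Put $n=H+1$, and suppose that $w>n^2$. Call a sequence $y_0,y_1,\ldots$ in $M$ {\it steep} if $y_{i-1}\npe y_i\Delta^{w-2}$ for all $i\geq 1$. Since $\ell(y_{i-1},y_i)\le w$, this implies $y_i\pe y_{i-1}\Delta$.

We claim that $y_n\pe y_0$ for every steep sequence. Suppose not, and put $u_i=y_i\Delta^{-i}$. Then $u_n\pe\cdots\pe u_0$ and $u_{i-1}\npe u_i\Delta^{w-1}$. Also $s(u_0,u_n)\ge1-n$, so $u_0\pe u_n\Delta^{w+n-1}$. For $1\le j\le n$ define
$$
e_j=u_j\Delta^{jn},\qquad p_j=u_{j-1}\wedge u_n\Delta^{(j+1)n}.
$$
Then $p_j\pe e_i$ for all $i\ne j$. The integer $m=w-1-jn$ is nonnegative, and $(j+1)n+m=w+n-1$, so $u_{j-1}\pe p_j\Delta^m$. If $p_j\pe e_j$, we would get $u_{j-1}\pe u_j\Delta^{w-1}$, which is false. Lemma~\ref{L:basic}(3) now gives $n\le H$. This contradiction proves the claim.

Fix $y_0\in M$, and let $Z$ be the set of all terms of finite steep sequences starting at $y_0$. By the claim, $Z$ is bounded above by $y_0\Delta^n$. Its join $z$ lies in $M$, by Lemma~\ref{L:basic}(2). Given $y\in M$, shift it by a power of $\Delta$ so that $s(y,z)=w-1$. Then some element of $Z$ is not below $y\Delta^{w-2}$, so $y\in Z$ and $y\pe z$. Hence $\ell(y,z)\le w-1$.

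Thus the set of points of $M$ within distance $w-1$ of every point of $M$ is nonempty. It is invariant and has diameter less than $w$, contrary to the choice of $w$.
\end{proof}

\begin{theorem}\label{T:periodic}
If the action of $\Gamma$ is periodic, there is a homomorphism $\Gamma\to\Z$ whose kernel fixes a point of $L$.
\end{theorem}

\begin{proof}
Define $q(\gamma)=\lim_n s(x,\gamma^nx)/n$. The limit exists by subadditivity, and does not depend on $x\in L$. Since the action is periodic, $q(\gamma^{-1})=-q(\gamma)$. Let $M$ be as in Lemma~\ref{L:center}, and put $w=(H+1)^2$. For $x\in M$ we have
$$
n\,s(x,\gamma x)\ \ge\ s(x,\gamma^nx)\ \ge\ -n\,s(\gamma x,x)\ \ge\ n\,(s(x,\gamma x)-w),
$$
and therefore
\begin{equation}\label{E:q}
q(\gamma)\le s(x,\gamma x)\le q(\gamma)+w .
\end{equation}
In particular $q(\gamma\gamma')\le q(\gamma)+q(\gamma')+2w$.

To remove the error term, we subdivide. For $k\ge1$ let $L^{(k)}$ be the set of nondecreasing maps $\alpha:\Z\to L$ with $\alpha(i+k)=\alpha(i)\Delta$. Order it pointwise, and define $(\alpha\Delta)(i)=\alpha(i+1)$. A chain in $[\alpha,\alpha\Delta]$ gives chains in the $k$ consecutive intervals $[\alpha(i),\alpha(i+1)]$, $0\le i<k$, whose lengths add up to at most $H$. So $L^{(k)}$ is a Garside lattice of height at most $H$, and $\Gamma$ acts on it.

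The equivariant map $L\to L^{(k)}$ sending $x$ to $i\mapsto x\Delta^{\lfloor i/k\rfloor}$ multiplies $s$ by $k$. So the action on $L^{(k)}$ is periodic, with $kq$ in place of $q$. The inequality above, applied to $L^{(k)}$, gives $q(\gamma\gamma')\le q(\gamma)+q(\gamma')+2w/k$. As $k$ is arbitrary, $q$ is subadditive. Applying this also to inverses, we see that $q$ is a homomorphism to $\mathbb R$.

By (\ref{E:q}), the orbit of $x\in M$ under $\ker q$ is bounded above, so $\ker q$ fixes a point. It remains to see that the image of $q$ is discrete. Let $q(\gamma)>0$. By (\ref{E:q}) applied to $\gamma^{-n}$, the points $\gamma^nx$ with $n\ge0$ lie above $x\Delta^{-w}$. Their meet $y$ belongs to $M$ and satisfies $y\pe\gamma y$. The inequality is strict, because $q(\gamma)\ne0$. If $n\,q(\gamma)\le1$, then $y\prec\gamma y\prec\cdots\prec\gamma^ny$ is a chain in $[y,y\Delta^{w+1}]$, so $n<(H+1)^{w+1}$ by the proof of Lemma~\ref{L:basic}(2). Hence the positive values of $q$ are bounded away from $0$.
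\end{proof}

\section{Reducible actions and the main theorem}
\label{S:reducible}

A group which preserves the class of a proper unbounded ideal acts on two Garside lattices of smaller height. They play the roles of a quotient and a subrepresentation. We will show that together they detect fixed points.

Let $L$ be any Garside lattice of height $H$, and let $\xi$ be a proper unbounded ideal of $L$. By Lemma~\ref{L:basic}(2), each ideal $\zeta$ has a largest element below any given $z\in L$. We denote it by $z\wedge\zeta$. A {\it filter} of $L$ is an ideal of $L^{op}$. For $z\in L$ consider the filter
$$
\psi(z)=\{x\in L : \ z\wedge\xi\Delta^{-k}\pe x\ \mbox{ for some }k\in\Z\}.
$$
It contains $z$, and it depends only on $z$ and on the class of $\xi$. We have $\psi(z\Delta)=\psi(z)\Delta$, and $z\pe z'$ implies $\psi(z)\supset\psi(z')$. So all the filters $\psi(z)$ are equivalent. Let $L^\xi$ be their class in $\B(L^{op})$. If a group preserves $L_\xi$, then $\psi$ is equivariant, so the group also preserves $L^\xi$.

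\begin{lemma}\label{L:filter}
The class $L^\xi$ is a Garside lattice of height smaller than $H$.
\end{lemma}

\begin{proof}
By Lemma~\ref{L:height} for $L^{op}$, it suffices to show that $\psi(z)$ is not $L$ and is not bounded below. If $z\Delta^{-1}\in\psi(z)$, then $z\wedge\xi\Delta^{-k}\pe z\Delta^{-1}$ for some $k$, and (\ref{E:convex}) shows that $\xi$ is bounded. If $x$ is a lower bound for $\psi(z)$, then $x\Delta^k\in\xi$ for all $k$, so $\xi=L$.
\end{proof}

\begin{lemma}\label{L:fixed}
Let $K$ be a finitely generated group acting on $L$ and preserving $L_\xi$. If $K$ fixes a point of $L_\xi$ and a point of $L^\xi$, then it fixes a point of $L$.
\end{lemma}

\begin{proof}
Replacing $\xi$ by an equivalent ideal, we may assume that $K$ fixes $\xi$. Let $\varphi\in L^\xi$ be a filter fixed by $K$. We first find $z$ with $\psi(z)=\varphi$.

Since $\varphi$ contains a shift of $\psi(z)$ for any $z$, it meets $\xi\Delta^{-k}$ for every $k$. If $z\in\varphi$ and $p\in\varphi\cap\xi\Delta^{-k}$, then $z\wedge p\in\varphi$ and $z\wedge p\pe z\wedge\xi\Delta^{-k}$. Hence $\psi(z)\subset\varphi$ for all $z\in\varphi$. By Lemma~\ref{L:basic}(2) for $L^\xi$, we can choose $z\in\varphi$ with $\psi(z)$ maximal. For any $z'\in\varphi$ we then have $z'\in\psi(z\wedge z')=\psi(z)$. So $\psi(z)=\varphi$.

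Put $p_k=z\wedge\xi\Delta^{-k}$. For $\gamma\in K$ we have $z\in\varphi=\psi(\gamma z)$. So for large $k$ the element $\gamma p_k=\gamma z\wedge\xi\Delta^{-k}$ is below $z$, and hence below $p_k$. Choose one $k$ for which this holds for all $\gamma$ in a finite symmetric generating set of $K$. Then $K$ fixes $p_k$.
\end{proof}

\begin{theorem}\label{T:main}
Let a group $\Gamma$ act on a Garside lattice $L$. Then $\Gamma$ contains $F_2$, or there are a subgroup $\Gamma_0$ of finite index and a homomorphism $\Gamma_0\to\Z^m$, for some $m$, whose kernel is locally elliptic.
\end{theorem}

\begin{proof}
We argue by induction on the height $H$, and assume that $\Gamma$ does not contain $F_2$. If the action is periodic, Theorem~\ref{T:periodic} applies. Otherwise, by Theorem~\ref{T:free}, it is not irreducible. So a subgroup $\Gamma_1$ of finite index preserves the class of a proper unbounded ideal $\xi$ of $\hL$. By Lemmas~\ref{L:height} and~\ref{L:filter}, it acts on the Garside lattices $\hL_\xi$ and $\hL^\xi$, which have height smaller than $H$. (For $H=1$ this case cannot occur.)

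Apply the induction hypothesis to these two actions. Let $\Gamma_0$ be the intersection of the two subgroups obtained, and let $\Gamma_0\to\Z^m$ be the product of the two homomorphisms. A finitely generated subgroup $K$ of the kernel fixes a point of $\hL_\xi$ and a point of $\hL^\xi$. By Lemma~\ref{L:fixed} it fixes a point of $\hL$. Hence the orbit $Ko$ lies below $o\Delta^k$ for some $k\in\N$, and $K$ fixes a point of $L$.
\end{proof}

\begin{corollary}\label{C:proper}
Let $\Gamma$ act on a Garside lattice, with point stabilizers of bounded finite order. Then every subgroup of $\Gamma$ either contains $F_2$ or is finitely generated and virtually abelian.
\end{corollary}

\begin{proof}
The hypothesis passes to subgroups. The finitely generated subgroups of a locally elliptic subgroup have bounded order, so that subgroup is finite. Hence the group $\Gamma_0$ of Theorem~\ref{T:main} is finitely generated and has finite commutator subgroup. Its center therefore has finite index.
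\end{proof}

\section{Applications}
\label{S:applications}

\subsection{Subgroups of Garside groups}

\begin{theorem}\label{T:garside}
Let $G$ be a Garside group. Every subgroup of $G$ either contains $F_2$, or has a subgroup of finite index isomorphic to $\Z^m$ for some $m\geq 0$. The same holds for the quotient of $G$ by any central subgroup.
\end{theorem}

\begin{proof}
The group $G$ acts freely on itself, so Corollary~\ref{C:proper} applies. For a subgroup of a central quotient, consider its preimage in $G$. A copy of $F_2$ in the preimage meets the center trivially, so it survives in the quotient. A quotient of a finitely generated virtually abelian group is of the same kind.
\end{proof}

In particular, amenable subgroups of $G$ are finitely generated and virtually abelian, no subgroup has intermediate growth, and torsion subgroups of $G/Z(G)$ are finite.

The same proof applies to the group of loops at an object of a Garside groupoid with finitely many simple morphisms \cite{Bes1}. Indeed, this group acts freely on the Garside lattice of morphisms starting at that object. So the alternative holds for the fundamental group of the complexified complement of any finite simplicial arrangement \cite{Del}. It also holds for the braid groups of well-generated complex reflection groups, which are Garside groups \cite{Bes2}.

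\subsection{Artin--Tits groups}

Outside the spherical case, the Tits alternative is known for Artin--Tits groups of type FC \cite{MP} and of dimension two \cite{Mar}, and for those which embed in braid groups. Irreducible Euclidean Artin--Tits groups are acylindrically hyperbolic \cite{Cal}, but this does not control all of their subgroups. We know of no earlier proof of the next result in the types $\widetilde E_6$, $\widetilde E_7$, $\widetilde E_8$ and $\widetilde F_4$.

\begin{theorem}\label{T:artin}
Let $A$ be an Artin--Tits group whose irreducible components are spherical or Euclidean. Every subgroup of $A$ either contains $F_2$ or is finitely generated and virtually abelian.
\end{theorem}

\begin{proof}
McCammond and Sulway \cite[Theorems A, B and C]{MS} embed each irreducible Euclidean Artin--Tits group in a Garside group whose interval $[1,\Delta]$ is infinite. That interval is graded by positive weights which are bounded away from $0$, so its chains have bounded length and Definition~\ref{D:group} is satisfied. Spherical Artin--Tits groups are Garside groups, and a finite product of Garside groups is a Garside group. Now apply Theorem~\ref{T:garside}.
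\end{proof}

Haettel and Huang \cite{HH2} proved that $A\times\Z$ is a Garside group when the Coxeter graph of $A$ is a cycle and all proper standard parabolic subgroups are spherical. So the conclusion holds for these groups as well.

\subsection{Torsion groups, and the limits of the method}

\begin{corollary}
A finitely generated torsion group acting on a Garside lattice fixes a point.
\end{corollary}

\begin{proof}
Such a group does not contain $F_2$. The subgroup $\Gamma_0$ of Theorem~\ref{T:main} is finitely generated and maps trivially to $\Z^m$, so it fixes a point. The whole group then has a finite orbit, and fixes its join.
\end{proof}

\begin{remark}
Condition (C) cannot be dropped from Theorem~\ref{T:main}. The bounded functions $\Z\to\Z$, with $f\Delta=f+1$, form a lattice satisfying (A) and (B). The solvable group $\Z\wr\Z$ acts on it by shifting the variable and adding functions of finite support. Every subgroup of finite index contains a nontrivial commutator, and such a commutator has no fixed point.

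We have not proved the Tits alternative for Helly groups or for biautomatic groups in general. Our proof also gives no bound on the lengths of the free generators it produces.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AMS} H. Abels, G. Margulis and G. Soifer, {\it Semigroups containing proximal linear maps}, Israel J. Math. {\bf 91} (1995), 1--30.

\bibitem{Bes1} D. Bessis, {\it Garside categories, periodic loops and cyclic sets}, arXiv:math/0610778.

\bibitem{Bes2} D. Bessis, {\it Finite complex reflection arrangements are $K(\pi,1)$}, Ann. of Math. {\bf 181} (2015), 809--904.

\bibitem{Best} M. Bestvina, {\it Non-positively curved aspects of Artin groups of finite type}, Geom. Topol. {\bf 3} (1999), 269--302.

\bibitem{BGGM} J. Birman, V. Gebhardt and J. Gonz\'alez-Meneses, {\it Conjugacy in Garside groups II: structure of the ultra summit set}, Groups Geom. Dyn. {\bf 2} (2008), 13--61.

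\bibitem{Cal} M. Calvez, {\it Euclidean Artin--Tits groups are acylindrically hyperbolic}, arXiv:2010.13145.

\bibitem{CL} P.-E. Caprace and A. Lytchak, {\it At infinity of finite-dimensional CAT(0) spaces}, Math. Ann. {\bf 346} (2010), 1--21.

\bibitem{CMW} R. Charney, J. Meier and K. Whittlesey, {\it Bestvina's normal form complex and the homology of Garside groups}, Geom. Dedicata {\bf 105} (2004), 171--188.

\bibitem{CW} A. Cohen and D. Wales, {\it Linearity of Artin groups of finite type}, Israel J. Math. {\bf 131} (2002), 101--123.

\bibitem{Deh} P. Dehornoy, {\it Groupes de Garside}, Ann. Sci. \'Ecole Norm. Sup. {\bf 35} (2002), 267--306.

\bibitem{DP} P. Dehornoy and L. Paris, {\it Gaussian groups and Garside groups, two generalisations of Artin groups}, Proc. London Math. Soc. {\bf 79} (1999), 569--604.

\bibitem{Del} P. Deligne, {\it Les immeubles des groupes de tresses g\'en\'eralis\'es}, Invent. Math. {\bf 17} (1972), 273--302.

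\bibitem{Digne} F. Digne, {\it On the linearity of Artin braid groups}, J. Algebra {\bf 268} (2003), 39--57.

\bibitem{Gar} F. Garside, {\it The braid group and other groups}, Quart. J. Math. Oxford {\bf 20} (1969), 235--254.

\bibitem{GM} I. Gol'dsheid and G. Margulis, {\it Lyapunov indices of a product of random matrices}, Russian Math. Surveys {\bf 44} (1989), no. 5, 11--71.

\bibitem{HH1} T. Haettel and J. Huang, {\it Lattices, Garside structures and weakly modular graphs}, J. Algebra {\bf 656} (2024).

\bibitem{HH2} T. Haettel and J. Huang, {\it New Garside structures and applications to Artin groups}, arXiv:2305.11622.

\bibitem{HO} J. Huang and D. Osajda, {\it Helly meets Garside and Artin}, Invent. Math. {\bf 225} (2021), 395--426.

\bibitem{Lee} S. J. Lee, {\it Garside groups are strongly translation discrete}, J. Algebra {\bf 309} (2007), 594--609.

\bibitem{Mar} A. Martin, {\it The Tits alternative for two-dimensional Artin groups and Wise's power alternative}, J. Algebra {\bf 656} (2024).

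\bibitem{MP} A. Martin and P. Przytycki, {\it Tits alternative for Artin groups of type FC}, J. Group Theory {\bf 23} (2020), 563--573.

\bibitem{MS} J. McCammond and R. Sulway, {\it Artin groups of Euclidean type}, Invent. Math. {\bf 210} (2017), 231--282.

\bibitem{OP} D. Osajda and P. Przytycki, {\it Tits alternative for $2$-dimensional CAT(0) complexes}, Forum Math. Pi {\bf 10} (2022), e25.

\bibitem{SW} M. Sageev and D. Wise, {\it The Tits alternative for CAT(0) cubical complexes}, Bull. London Math. Soc. {\bf 37} (2005), 706--710.

\bibitem{Tits} J. Tits, {\it Free subgroups in linear groups}, J. Algebra {\bf 20} (1972), 250--270.

\end{thebibliography}
\end{document}
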